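# Infinitely many Suzuki groups are Galois groups over ℚ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every odd integer $a$ has an odd multiple $b\ge3$ such that the simple Suzuki group $\mathrm{Sz}(2^b)$ is a Galois group over $\mathbb Q$. The starting point is that the metaplectic cover disappears modulo 2. This turns the Shimura correspondence into a symmetry of mod 2 Hecke eigensystems on a definite $\mathrm{SO}_5$, which acts on Galois representations by the exceptional isogeny of $\mathrm{Sp}_4$. A parity count then produces an orbit of odd length.

## 1. Introduction

Let $k=\overline{\mathbb F}_2$. The group $\mathrm{Sp}_4(k)$ has an exceptional isogeny $s$, whose square is the Frobenius map. It sends an element with eigenvalues $x^{\pm1},y^{\pm1}$ to one with eigenvalues $(xy)^{\pm1},(x/y)^{\pm1}$. For odd $b$, the fixed group of $s^b$ is the Suzuki group $\mathrm{Sz}(2^b)$, which is simple for $b\geq3$.

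**Previous results.** Khare, Larsen and Savin [KLS] used automorphic forms to realise infinitely many finite symplectic groups of any given rank and characteristic as Galois groups over $\mathbb Q$. Their construction does not produce Suzuki groups. The smallest simple Suzuki group, $\mathrm{Sz}(8)$, was realised only recently, by Biallas (I rely on the account in [Sha, §1]). I know of no earlier realisation of any other simple Suzuki group over $\mathbb Q$.

**New results.**

**Theorem A.** *For every odd $a\ge1$ there is an odd multiple $b\ge3$ of $a$ such that $\mathrm{Sz}(2^b)$ is a Galois group over $\mathbb Q$. In particular, infinitely many simple Suzuki groups are Galois groups over $\mathbb Q$.*

This follows from a statement with prescribed ramification. Throughout, "unramified" refers to finite primes.

**Theorem B.** *Let $q\equiv\pm1 \pmod 8$ be a prime, and let $r$ be an odd divisor of $q^2+1$ such that*

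1. *$5\mid r$ and $5\nmid (q^2+1)/r$;*
2. *$1+q$ has odd order in $(\mathbb Z/r)^\times/\langle q\rangle$.*

*Then for some odd $b\ge3$ there is a Galois extension of $\mathbb Q$ with group $\mathrm{Sz}(2^b)$, unramified outside $\{2,q\}$, whose inertia groups at $q$ are cyclic of order $r$.*

**Corollary C.** *For every prime $q\equiv\pm7,\pm17\pmod{40}$, some simple Suzuki group is the Galois group of an extension of $\mathbb Q$ unramified outside $\{2,q\}$. For $q=7$, one of $\mathrm{Sz}(2^5)$, $\mathrm{Sz}(2^{15})$, $\mathrm{Sz}(2^{25})$ occurs.*

As in [KLS], the method does not allow us to prescribe $b$ exactly.

**Method.** Trias [Tri], building on Chinello and Turchetti [CT], studies the Weil representation with integral and modular coefficients. In coefficient characteristic 2 the Weil factors become trivial and the metaplectic group splits. We apply this idea to orbital integrals. Modulo 2, the comparison of $\mathrm{Mp}_4$ with $\mathrm{SO}_5$ becomes a comparison of $\mathrm{Sp}_4$ with $\mathrm{SO}_5$. The isogeny $\mathrm{Sp}_4=\mathrm{Spin}_5\to\mathrm{SO}_5$ gives a second comparison, and the two differ by $s$.

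Functoriality along homomorphisms that exist only in positive characteristic appears, by a different method, in Treumann–Venkatesh [TV]. The auxiliary supercuspidal prime comes from [KLS]. Shaska [Sha] obtains certain unitary groups from computed eigensystems that are fixed by an involution.

**Inputs.** We use the metaplectic fundamental lemma and Arthur's classification [Art], in the forms stated in §3 and §5. The results left pending in [Art] are supplied by the preprints [AGIKMS] and [HD]. No computer calculation is used.

## 2. Notation

Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_2$. Let $\mathcal O$ be the valuation ring and $\mathfrak p$ its maximal ideal, so that $\mathcal O/\mathfrak p=k$. The sign $\equiv$ without a modulus means congruence modulo $\mathfrak p$. For an odd prime $p$,

$$u\equiv 1\quad\text{for all } u\in\mu_8\cdot p^{\mathbb Z/2}.\tag{2.1}$$

Let $V=\mathbb Q^5$ with the form $Q(x)=\sum x_i^2$. Put $G=\mathrm{SO}(V)$ and $J=\mathrm{Spin}(V)$, with covering map $\iota:J\to G$. The group $J$ is also the unitary group of the standard hermitian form on $D^2$, where $D=(-1,-1)_{\mathbb Q}$. For odd $p$, put $K_p=\mathrm{SO}_5(\mathbb Z_p)$ and $K_p^J=\iota^{-1}(K_p)$. We identify $(J(\mathbb Q_p),K_p^J)$ with $(\mathrm{Sp}_4(\mathbb Q_p),\mathrm{Sp}_4(\mathbb Z_p))$.

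For $\delta\in J$, let $f_\delta(z)$ be its reduced characteristic polynomial. For $\delta\in G$, write its characteristic polynomial as $(z-1)f_\delta(z)$. In both cases $f_\delta$ is a monic palindromic quartic, called *the polynomial of $\delta$*. If $\delta\in J$ and $f_\delta$ has roots $x^{\pm1},y^{\pm1}$, then $f_{\iota\delta}$ has roots $(xy)^{\pm1},(x/y)^{\pm1}$. By Zassenhaus's formula, the spinor norm of $g\in G$ is

$$\mathrm{sn}(g)=f_g(-1)\ \text{ modulo squares, if } f_g(-1)\neq0.\tag{2.2}$$

For odd $p$, let $\mathcal H_p^J$ and $\mathcal H_p^G$ be the spherical Hecke algebras with coefficients in $\mathcal O$. Use the roots of $f_\delta$ as coordinates on the split tori. The Satake transform $h\mapsto\hat h$ then identifies each algebra with $\mathcal O[x^{\pm1},y^{\pm1}]^W$, where $W$ is the group of signed permutations. Define an endomorphism $\tau$ of $\mathcal H_p^G$ by

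$$\widehat{\tau h}(x,y)=\hat h(xy,x/y).$$

The map $\iota$ embeds $J(\mathbb Q_p)/K_p^J$ in $G(\mathbb Q_p)/K_p$ and takes $K_p^J$-orbits onto $K_p$-orbits. Extension by zero therefore defines $\iota_*:\mathcal H_p^J\to\mathcal H_p^G$. Since $\iota$ is an isomorphism on unipotent radicals,

$$\widehat{\iota_*h}(x,y)=\hat h(xy,x/y).\tag{2.3}$$

Now let $p$ be any prime and $f\in\mathbb Q_p[z]$ a separable monic palindromic quartic. The algebra $L_p=\mathbb Q_p[z]/(f)$ has the involution $z\mapsto z^{-1}$, with fixed algebra $L_{0,p}$. The centraliser of an element of $J$ or $G$ with polynomial $f$ is the norm-one torus $T$ of $L_p/L_{0,p}$. Put

$$C_p=H^1(\mathbb Q_p,T)=L_{0,p}^\times/\mathrm{Nm}\,L_p^\times .$$

Let $\mathrm{sgn}_p:C_p\to\{\pm1\}$ be the product of the norm residue characters of the factors of $L_{0,p}$. The conjugacy classes in $J(\mathbb Q_p)$ with polynomial $f$ form a $C_p$-torsor. After choosing a base point, we denote them by $\delta_c$ for $c\in C_p$.

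We write $\mathrm{Orb}(\delta,h)$ for orbital integrals. We write $\mathrm{SOrb}(f,h)$ for the sum of $\mathrm{Orb}(\delta,h)$ over the classes in $G(\mathbb Q_p)$ with polynomial $f$. The maximal compact subgroup of $T(\mathbb Q_p)$ has volume 1. Unless stated otherwise, so do $K_p$ and $K_p^J$.

## 3. The metaplectic fundamental lemma modulo 2

Let $p$ be odd, and fix an additive character of $\mathbb Q_p$ of conductor $\mathbb Z_p$. Let $\tilde J$ be the eightfold metaplectic cover of $J(\mathbb Q_p)$, with Weil representation $\omega$ and character $\Theta$. The group $K_p^J$ lifts to $\tilde J$ so as to fix the vector $v_0=1_{\mathbb Z_p^2}$ of the Schrödinger model. In particular $-1$ has a distinguished central lift. For regular semisimple $\tilde\delta$, put

$$\Delta(\tilde\delta)=\Theta(-\tilde\delta)/|\Theta(-\tilde\delta)|.$$

The functions $\Delta(\tilde\delta)$ and $\Delta(-\tilde\delta)$ are Li's transfer factors for the endoscopic data $(2,0)$ and $(0,2)$. We use three known facts.

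**(M1)** [Li1, §§4–5] The function $\Delta$ is a genuine class function with values in $\mu_8$. It equals 1 on the elements of $K_p^J$ with regular semisimple reduction.

**(M2)** (The cocycle property, [Li1, §5].) For fixed $f$, we have $\Delta(-\tilde\delta_c)/\Delta(\tilde\delta_c)=\epsilon\,\mathrm{sgn}_p(c)$, with $\epsilon$ independent of $c$.

**(M3)** (The spherical fundamental lemma, [Luo1], [Li2, Theorem 3.11.1].) Let $\tilde h$ be a compactly supported anti-genuine $K_p^J$-bi-invariant function on $\tilde J$. Let $h^G$ be the spherical function on $G(\mathbb Q_p)$ with the same Satake transform. Then

$$|D^J(f)|^{1/2}\sum_{c\in C_p}\Delta(\tilde\delta_c)\,\mathrm{Orb}(\tilde\delta_c,\tilde h)=|D^G(f)|^{1/2}\,\mathrm{SOrb}(f,h^G),$$

where $D^J$ and $D^G$ are the Weyl discriminants.

We need (M3) for every odd $p$, so we note why small primes are covered. By Li's transfer theorem [Li1], the identity holds with some function $h'$ in place of $h^G$. Luo's character identity [Luo2, Main Theorem] holds over every $p$-adic field. It says that the stable character of a tempered parameter $\phi$, evaluated at $h'$, is the sum of the traces of $\tilde h$ over the metaplectic packet of $\phi$. These packets are defined by the theta correspondence [GS], which preserves spherical representations and their Satake parameters. The sum is therefore the value of the Satake transform at $\phi(\mathrm{Frob})$ if $\phi$ is unramified, and zero otherwise. The stable character takes the same value at $h^G$. Since stable tempered characters determine stable orbital integrals, we may take $h'=h^G$.

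**Proposition 3.1.** *Let $h\in\mathcal H_p^J$. There exist $h^G\in\mathcal H_p^G$ and an $\mathcal O$-valued function $h^\sharp$ on the regular semisimple set of $J(\mathbb Q_p)$ with the following properties.*

*(a) The function $h^\sharp$ is invariant under $K_p^J$-conjugation and vanishes where $h$ does. Moreover $h^\sharp\equiv h$ pointwise, and $\widehat{h^G}\equiv\hat h$.*

*(b) For every separable $f$, we have $\sum_c\mathrm{Orb}(\delta_c,h^\sharp)=\mathrm{SOrb}(f,h^G)$.*

*(c) Suppose $h$ is the unit. Then $h^G$ is the unit, $h^\sharp=1$ on the elements of $K_p^J$ with regular semisimple reduction, and*

$$\sum_c\mathrm{sgn}_p(c)\,\mathrm{Orb}(\delta_c,h^\sharp)=0\quad\text{whenever } \mathrm{ord}_p f(1)\text{ is odd.}$$

*Proof.* The matrix coefficient $\xi(\tilde g)=\langle\omega(\tilde g)v_0,v_0\rangle$ is genuine and $K_p^J$-bi-invariant. On a lift of $\mathrm{diag}(p^i,p^j,p^{-j},p^{-i})$, its value lies in $\mu_8\,p^{-(|i|+|j|)/2}$. By the Cartan decomposition and (2.1), $\xi\equiv1$ everywhere.

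Put $\tilde h=h\,\xi^{-1}$. This function is anti-genuine, $\mathcal O$-valued, and congruent to the pullback of $h$. Let $B$ be the standard Borel subgroup and $N$ its unipotent radical. The coefficient of a cocharacter $\lambda$ in the Satake transform of $\tilde h$ is

$$\delta_B^{1/2}(\lambda(p))\sum_{u\in N(\mathbb Q_p)/N(\mathbb Z_p)}\tilde h(\tilde\lambda u)$$

for a certain lift $\tilde\lambda$ of $\lambda(p)$. Whatever the lift, this is congruent to the corresponding coefficient of $\hat h$. So the function $h^G$ of (M3) lies in $\mathcal H^G_p$ and satisfies $\widehat{h^G}\equiv\hat h$.

Define

$$h^\sharp(\delta)=|D^J(f_\delta)/D^G(f_\delta)|^{1/2}\,\Delta(\tilde\delta)\,\tilde h(\tilde\delta).$$

This is independent of the lift $\tilde\delta$. Now (a) follows from (M1) and (2.1), and (b) is (M3).

If $h$ is the unit, so are $\tilde h$ and $h^G$, and (M1) gives the stated values of $h^\sharp$. Also $\tilde h(-\tilde g)=\tilde h(\tilde g)$. By (M2), the sum in (c) is a multiple of

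$$\sum_c\Delta(-\tilde\delta_c)\,\mathrm{Orb}(-\tilde\delta_c,\tilde h).$$

By (M3), this is a multiple of $\mathrm{SOrb}(f(-z),1_{K_p})$. An element of $G(\mathbb Q_p)$ with polynomial $f(-z)$ has spinor norm $f(1)$, by (2.2). Spinor norms of elements of $K_p$ have even valuation, so the integral vanishes when $\mathrm{ord}_pf(1)$ is odd. ∎

## 4. A trace congruence

From now on, $q$ is a prime with $q\equiv\pm1\pmod 8$ and $5\mid q^2+1$. Put $n=(q^2+1)/2$. This is odd and at least 25. Let $\mu\subset\mathbb F_{q^4}^\times$ be the group of $n$-th roots of unity. Since $n$ is prime to $q^2-1$, the map $t\mapsto t^{1+q}$ is an automorphism of $\mu$. For the same reason, every $t\ne1$ in $\mu$ has a minimal polynomial $f_t\in\mathbb F_q[z]$ of degree 4, with roots $t^{\pm1},t^{\pm q}$. We claim that

$$f_t(1)\text{ is a non-square in }\mathbb F_q.\tag{4.1}$$

Indeed, write $t=u^2$ with $u\in\mu$. Then $f_t(1)$ is the norm from $\mathbb F_{q^2}$ of $-(u-u^{-1})^2$. This element is a non-square in $\mathbb F_{q^2}$, because $-1$ is a square there and $u-u^{-1}\notin\mathbb F_{q^2}$. Its norm is therefore a non-square.

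Write a Coxeter torus of $G(\mathbb F_q)$ as $\{g_t:t\in\pm\mu\}$, where $g_t$ has eigenvalues $1,t^{\pm1},t^{\pm q}$. Let $\Omega=\iota J(\mathbb F_q)$ be the kernel of the spinor norm, of index 2 in $G(\mathbb F_q)$. For $t\in\mu\smallsetminus\{1\}$ we have $g_t\in\Omega$, while $g_{-t}\notin\Omega$ by (2.2) and (4.1).

### 4.1. The Hecke module

Let $U=\{g\in\mathrm{SO}_5(\mathbb Z_2):g\equiv1\bmod2\}$ and $U^J=\iota^{-1}(U)$. Both are pro-2 groups. Let $E=U\cap\mathrm{SO}_5(\mathbb Z)$, the group of 16 diagonal sign matrices of determinant 1. Let $\gamma\in\mathrm{SO}_5(\mathbb Z)$ be the matrix of a 5-cycle, and let $\gamma_J\in J(\mathbb Q)$ be its lift of order 5.

**Lemma 4.1.** *We have $\mathrm{SO}_5(\mathbb Z_2)=\mathrm{SO}_5(\mathbb Z)\,U$. Spinor norms of elements of $U$ have even valuation.*

*Proof.* Computing modulo 4 shows that a column of $g\in \mathrm{SO}_5(\mathbb Z_2)$ has one or five odd entries. A column with five would have odd inner product with every other column. So $g$ is a permutation matrix modulo 2, which proves the first claim.

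Let $g\equiv1\bmod 2$ be orthogonal. The vectors $v_\pm=(ge_1\pm e_1)/2$ are integral and satisfy $Q(v_+)+Q(v_-)=1$. So one of them has unit norm. The reflection in that vector is congruent to 1 modulo 2 and sends $ge_1$ to $\pm e_1$. Compose with the reflection in $e_1$ if necessary, and induct on the dimension. This shows that $g$ is a product of reflections in vectors of unit norm. ∎

Let $K(q)$ and $K^J(q)$ be the principal congruence subgroups at $q$. Put

$$K=U\times K(q)\times\prod_{p\nmid2q}K_p,\qquad K^J=U^J\times K^J(q)\times\prod_{p\nmid 2q}K_p^J .$$

The lattice $\mathbb Z^5$ is alone in its genus. With Lemma 4.1, this gives $G(\mathbb A_f)=G(\mathbb Q)\cdot(U\times\prod_{p>2}K_p)$, and hence

$$Y_G:=G(\mathbb Q)\backslash G(\mathbb A_f)/K=E\backslash G(\mathbb F_q).$$

Given $x\in J(\mathbb A_f)$, write $\iota(x)=g\kappa$ according to this decomposition. The spinor norm of $g$ is positive and has even valuation at every prime, so $g\in\iota J(\mathbb Q)$. Likewise $E\subset\iota J(\mathbb Q)$. Therefore $\iota$ induces a bijection

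$$J(\mathbb Q)\backslash J(\mathbb A_f)/K^J\ \xrightarrow{\ \sim\ }\ Y:=E\backslash\Omega .\tag{4.2}$$

Choose the sign so that $q^*=\pm q\equiv1\pmod 8$. Let $P$ be the set of odd primes that split in $\mathbb Q(\sqrt{q^*})$. These are the odd primes that are non-zero squares modulo $q$. Put $\mathcal H=\bigotimes_{p\in P}\mathcal H_p^G$, and let $\tau$ act on every factor.

Consider the character $x\mapsto\prod_p(\mathrm{sn}\,x_p,q^*)_p$ of $G(\mathbb A_f)$, defined by Hilbert symbols. It is trivial on $G(\mathbb Q)$ and on $K$, and it takes the value 1 exactly on $Y\subset Y_G$. It is also trivial on $G(\mathbb Q_p)$ for $p\in P\cup\{2\}$. Hence

$$M=\{\text{functions }Y\to\mathcal O\}$$

carries commuting actions of $\mathcal H$, of $\Omega$ (by right translation at $q$), and of $\mathrm{SO}_5(\mathbb Z_2)/U\cong S_5$ (by right translation at 2). The last action corresponds to left multiplication of $\mathrm{SO}_5(\mathbb Z)/E$ on $E\backslash\Omega$. In particular $\gamma$ acts on $M$.

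**Theorem 4.2.** *For all $h\in\mathcal H$ and $t\in\mu\smallsetminus\{1\}$,*

$$\mathrm{tr}(\gamma\,g_t\,h\mid M)\equiv\mathrm{tr}(\gamma\,g_{t^{1+q}}\,\tau h\mid M).$$

### 4.2. Orbital integrals at 2 and q

Fix $t$, and choose $j_t\in J(\mathbb F_q)$ with polynomial $f_t$. Lift $g_t$ and $j_t$ to elements of $K_q$ and $K_q^J$ of the same order.

**Lemma 4.3.** *Let $(p,w,N)$ be one of*

$$(2,\gamma,U),\quad(2,\gamma_J,U^J),\quad(q,g_t,K(q)),\quad(q,j_t,K^J(q)),$$

*and give $N$ volume 1. The polynomial of every element of $wN$ lies in $\mathbb Z_p[z]$ and is congruent to $f_w$ modulo $p$. For every monic palindromic quartic $f$ with this property, exactly one conjugacy class with polynomial $f$ meets $wN$. The orbital integral of $1_{wN}$ over this class is $p^2+1$.*

*Proof.* The polynomial $f_w$ is irreducible modulo $p$. So the centraliser $Z$ of $w$ is the norm-one group of the unramified quartic extension $L_p$ of $\mathbb Q_p$ over its quadratic subfield. Thus $Z=\mu_{p^2+1}\times Z^+$, where $Z^+$ is the pro-$p$ group of elements congruent to 1.

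We claim that $Z\cap N=Z^+$. One inclusion holds because $N$ is pro-$p$. For the other, suppose first that $N\ne U^J$. The ring $\mathbb Z_p[w]$ acts on the standard lattice and equals $\mathcal O_{L_p}$ or $\mathbb Z_p\times\mathcal O_{L_p}$. So $Z^+$ acts trivially on the lattice modulo $p$, as required. If $N=U^J$, then $\iota(Z^+)$ is a pro-2 subgroup of the centraliser of $\gamma$, so it lies in $U$ by the case just treated.

By the Schur–Zassenhaus theorem, the prime-to-$p$ part of any element of $wN$ is $N$-conjugate to $w$. So every element of $wN$ is $N$-conjugate to an element of $wZ^+$. This proves the first assertion.

By Hensel's lemma, $f$ has a unique root $\alpha\in L_p$ congruent to $w$. Uniqueness gives $\bar\alpha^{-1}=\alpha$. Thus $wZ^+$ contains exactly one element $\delta$ with polynomial $f$. It follows that $x^{-1}\delta x\in wN$ if and only if $x\in ZN$. The orbital integral is therefore $[Z:Z^+]=p^2+1$. ∎

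### 4.3. Proof of Theorem 4.2

We may assume that $h=\bigotimes h_p$. For $p\nmid2q$ outside $P$, let $h_p$ be the unit. Let $h_p^J\in\mathcal H_p^J$ have the same Satake transform as $h_p$, so that $\iota_*h_p^J=\tau h_p$ by (2.3). Applying Proposition 3.1 to $h_p^J$ gives $h_p^\sharp$ and $h_p^G$, with $h_p^G\equiv h_p$. Put

$$\varphi^J=1_{\gamma_JU^J}\otimes1_{j_tK^J(q)}\otimes\bigotimes_{p\nmid 2q} h_p^J,\qquad \varphi^G=1_{\gamma U}\otimes1_{g_tK(q)}\otimes\bigotimes_{p\nmid 2q} h_p^G .$$

These act on the functions on the two double coset spaces, where $K^J$ and $K$ have volume 1.

The elements $\iota(j_t)$ and $g_{t^{1+q}}$ have the same polynomial, so they are conjugate in $G(\mathbb F_q)$. They are conjugate in $\Omega$, since their centralisers are not contained in $\Omega$. By (4.2),

$$\mathrm{tr}\,\varphi^J=\mathrm{tr}(\gamma\,g_{t^{1+q}}\,\tau h\mid M).$$

Translation by $g_{-t}$ commutes with $\varphi^G$ and exchanges $Y$ with its complement in $Y_G$. Hence

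$$\tfrac12\,\mathrm{tr}\,\varphi^G=\mathrm{tr}\Big(\gamma\,g_t\,\textstyle\bigotimes h_p^G\ \Big|\ M\Big)\equiv\mathrm{tr}(\gamma\,g_t\,h\mid M).$$

It remains to prove that $\mathrm{tr}\,\varphi^J\equiv\frac12\mathrm{tr}\,\varphi^G$.

**Step 1: inserting the metaplectic factors.** Let $(H,K^H)$ be $(J,K^J)$ or $(G,K)$. The group $H(\mathbb Q)$ acts freely on $H(\mathbb A_f)/K^H$, because the stabilisers are finite and the level at $q$ is torsion-free. The trace formula reads

$$\mathrm{tr}\,\varphi^H=\sum_\delta\ \sum_{x\in T_\delta(\mathbb Q)\backslash H(\mathbb A_f)/K^H}\varphi^H(x^{-1}\delta x)=\sum_\delta \mathrm{vol}\big(T_\delta(\mathbb Q)\backslash T_\delta(\mathbb A_f)\big)\prod_p\mathrm{Orb}(\delta,\varphi^H_p).\tag{4.3}$$

Here $\delta$ runs over the conjugacy classes of $H(\mathbb Q)$, and $T_\delta$ is the centraliser of $\delta$.

If $\delta$ contributes, then by Lemma 4.3 its polynomial $f$ is integral at 2 and $q$. It reduces to the cyclotomic polynomial $\Phi_5$ modulo 2 and to $f_t$ modulo $q$. Its roots lie on the unit circle, since $H(\mathbb R)$ is compact. Call a monic palindromic quartic in $\mathbb Q[z]$ with these properties *admissible*.

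Let $\varphi^\sharp$ be $\varphi^J$ with each $h_p^J$ replaced by $h_p^\sharp$. Let $\Sigma^\sharp$ be the sum (4.3) for $J$, formed with $\varphi^\sharp$. The middle expression in (4.3) is a finite sum without denominators. So Proposition 3.1(a) gives

$$\Sigma^\sharp\equiv\mathrm{tr}\,\varphi^J.$$

We now show that $\Sigma^\sharp=\frac12\mathrm{tr}\,\varphi^G$ exactly. The argument is a simple case of the Langlands–Kottwitz stabilisation [Kot].

Fix an admissible $f$. Then $L=\mathbb Q[z]/(f)$ is a quartic CM field in which 2 is inert. Let $L_0$ be its real subfield, and let $L_0^+$ be the group of totally positive elements of $L_0$. The volume in (4.3) is the same number $v_f$ for all classes with polynomial $f$, in either group. Class field theory gives an exact sequence

$$1\to L_0^+/\mathrm{Nm}\,L^\times\to\bigoplus_pC_p\xrightarrow{\ \prod\mathrm{sgn}_p\ }\{\pm1\}.\tag{4.4}$$

For almost all $p$, only one local class with polynomial $f$ meets the hyperspecial subgroup, and its orbital integral is 1 [Kot, §7]. So the products below are finite.

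**Step 2: the contribution of $f$ for $G$.** For $c\in L_0^\times$, let $V_c$ be the orthogonal sum of $(L,\mathrm{Tr}(cu\bar u))$ and a line, chosen so that $V_c$ has determinant 1. Use the same notation locally. Over $\mathbb Q$ or $\mathbb Q_p$, the classes in $G$ with polynomial $f$ correspond bijectively to those $c$, modulo norms, for which $V_c\cong V$.

The Hasse invariant of $V_c$ at $p$ is $\mathrm{sgn}_p(c)$ times that of $V_1$ [Mil, Theorem 2.7]. So the local condition is $\mathrm{sgn}_p(c)=\epsilon_p$, where $\epsilon_p$ is the ratio of the Hasse invariants of $V_1$ and $V$. Both of these spaces are positive definite, so $\prod_p\epsilon_p=1$.

By (4.4) and the Hasse–Minkowski theorem, every element of $\bigoplus C_p$ satisfying the local conditions comes from exactly one global class. The contribution of $f$ to $\mathrm{tr}\,\varphi^G$ is therefore

$$I(f)=v_f\cdot5\,(q^2+1)\prod_{p\nmid2q}\mathrm{SOrb}(f,h_p^G).$$

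**Step 3: the contribution of $f$ for $J$.** The field $L$ splits $D$, so it embeds in $M_2(D)$. The image $\delta_1$ of $z$ generates a relatively compact subgroup of $\mathrm{GL}_2(D\otimes\mathbb R)$. Hence the rational vector space of $\delta_1$-invariant hermitian forms on $D^2$ contains a positive definite form $\langle\,,\rangle$. All positive definite forms on $D^2$ are isometric, so we may assume that $\delta_1\in J(\mathbb Q)$.

The invariant positive definite forms are the forms $\langle cu,v\rangle$ with $c\in L_0^+$. So the global classes with polynomial $f$ are parametrised by $L_0^+/\mathrm{Nm}\,L^\times$. Take $\delta_1$ as the base point at every $p$. By (4.4), the contribution of $f$ to $\Sigma^\sharp$ is

$$\frac{v_f}2\Big(\prod_p\sum_{c\in C_p}\mathrm{Orb}(\delta_c,\varphi_p^\sharp)+\prod_p\sum_{c\in C_p}\mathrm{sgn}_p(c)\,\mathrm{Orb}(\delta_c,\varphi_p^\sharp)\Big).$$

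By Lemma 4.3 and Proposition 3.1(b), the first product contributes $I(f)/2$.

The second product vanishes. Indeed, the rational number $f(1)$ is positive, is a unit at 2 and $q$, and is a non-square modulo $q$ by (4.1). So it has odd valuation at some prime $p\nmid2q$ that is a non-square modulo $q$. This prime is not in $P$, so $h_p^J$ is the unit. The factor at $p$ is then zero, by Proposition 3.1(c).

Summing over admissible $f$ gives $\Sigma^\sharp=\frac12\mathrm{tr}\,\varphi^G$. ∎

## 5. Galois representations

Let $\theta$ be a non-trivial character of $\mu$. Its class $[\theta]=\{\theta^{q^i}:0\le i\le3\}$ has four elements. Each of the two extensions $\tilde\theta$ of $\theta$ to $\pm\mu$ gives an irreducible cuspidal Deligne–Lusztig representation $R_{\tilde\theta}$ of $G(\mathbb F_q)$, of degree $(q^2-1)^2$. Both restrict to the same irreducible representation $\sigma_\theta$ of $\Omega$, and

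$$\mathrm{tr}\,\sigma_\theta(g_t)=\eta_\theta(t):=\sum_{i=0}^3\theta(t^{q^i})\qquad(t\in\mu\smallsetminus\{1\}).\tag{5.1}$$

Every other irreducible character of $\Omega$ is constant on these elements $g_t$. This follows from the formula for character values at regular semisimple elements [DL, (7.6.2)], applied to $\mathrm{Sp}_4(\mathbb F_q)$: only the trivial character of the torus can contribute.

An *eigensystem* is an $\mathcal O$-algebra homomorphism $m:\mathcal H\to k$. It is given by Satake parameters $(x_p,y_p)\in(k^\times)^2/W$ for $p\in P$. The eigensystem $m\circ\tau$ has parameters $(x_py_p,x_p/y_p)$, and $m\circ\tau^2$ has parameters $(x_p^2,y_p^2)$. In particular, $m\mapsto m\circ\tau$ is injective.

The Hecke action is defined over $\mathbb Z$ and $\mathcal O$ is henselian. So $M=\bigoplus_mM_m$, where $M_m/\mathfrak pM_m$ is the generalised $m$-eigenspace of $M/\mathfrak pM$.

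**Proposition 5.1.** *Suppose $\sigma_\theta$ occurs in $M_m\otimes\mathbb C$. Then there is a continuous representation $\rho_m:\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)\to\mathrm{Sp}_4(k)$, unramified outside $\{2,q\}$, with the following properties.*

*(a) For $p\in P$, the eigenvalues of $\rho_m(\mathrm{Frob}_p)$ are $x_p^{\pm1},y_p^{\pm1}$.*

*(b) The representation $\rho_m$ is tame at $q$. A fixed generator of tame inertia has eigenvalues $\theta(t_0)^{q^i}\bmod\mathfrak p$ for $0\le i\le 3$, where $t_0$ is a generator of $\mu$ independent of $m$ and $\theta$.*

*(c) The restriction of $\rho_m$ to a decomposition group at $q$ is irreducible.*

*Proof.* Choose a Hecke eigenvector in the $\sigma_\theta$-isotypic part of $M_m\otimes\mathbb C$, and extend it by zero to $Y_G$. It has a non-zero projection to some automorphic representation $\pi$ of $G(\mathbb A)$. This $\pi$ is trivial at infinity and spherical outside $\{2,q\}$. Its Satake parameters at $p\in P$ reduce to those of $m$.

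The space $\pi_q^{K(q)}$ contains some $R_{\tilde\theta}$. So $\pi_q$ is the depth-zero supercuspidal representation compactly induced from $R_{\tilde\theta}$. By [Sav] (see also [LS]), its Langlands parameter $\phi$ is a tame irreducible four-dimensional representation of the Weil group. A generator of tame inertia has eigenvalues $\tilde\theta(\tilde t_0)^{q^i}$, for a fixed generator $\tilde t_0$ of $\pm\mu$.

By [Ish], the near equivalence class of $\pi$ has a global Arthur parameter $\Psi$. Moreover, if $\Psi$ is generic, then every $\pi_v$ lies in the packet of $\Psi_v$. We check that $\Psi$ is a single cuspidal representation of $\mathrm{GL}_4$.

The stabilised trace formula and the stable multiplicity formula [Art, Lemma 3.3.1 and Theorem 4.1.2] express the trace on this near equivalence class in terms of the stable characters attached to $\Psi$ on the split groups $\mathrm{SO}_5$ and $\mathrm{SO}_3\times\mathrm{SO}_3$. The group $G$ is split at $q$. So by [Art, Theorem 2.2.1], each term is, as a distribution at $q$, a linear combination of characters of members of the packet of $\Psi_q$. By linear independence of characters, $\pi_q$ is a constituent of such a member.

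All such constituents have the same infinitesimal parameter (extended cuspidal support) as $\Psi_q$ [Mœ, §4]. This means that $\phi$ is equivalent to

$$w\mapsto\Psi_q(w,d_w,d_w),\qquad d_w=\mathrm{diag}(|w|^{1/2},|w|^{-1/2}).$$

Since $\phi$ is irreducible, $\Psi_q$ is irreducible and trivial on both copies of $\mathrm{SL}_2$. Thus $\Psi$ is a self-dual cuspidal representation $\Pi$ of $\mathrm{GL}_4(\mathbb A)$, and $\Pi_q$ has parameter $\phi$. In particular $\Psi$ is generic. So $\Pi$ is unramified outside $\{2,q\}$, with the same Satake parameters as $\pi$, and $\Pi_\infty$ has infinitesimal character $(\pm\frac32,\pm\frac12)$.

By [BLGGT, Theorem 2.1.1], there is a 2-adic Galois representation whose Frobenius-semisimple Weil–Deligne representation at every odd $p$ corresponds to $\Pi_p\otimes|\det|^{-3/2}$. Let $\rho_m$ be its semisimplified reduction. The twist disappears by (2.1), which gives (a), (b) and the statement on ramification. The four eigenvalues in (b) are distinct, and Frobenius at $q$ permutes their eigenlines cyclically. This gives (c).

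Finally, $\rho_m$ is irreducible and self-dual, so it preserves a non-degenerate bilinear form $B$, unique up to a scalar. In characteristic 2, uniqueness forces $B$ to be symmetric. Then $v\mapsto B(v,v)^{1/2}$ is an invariant linear form, so it is zero. Thus $B$ is alternating. ∎

**Lemma 5.2.** *A continuous semisimple representation $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)\to\mathrm{GL}_4(k)$, unramified outside $\{2,q\}$, is determined by its Frobenius eigenvalues at the primes in $P$.*

*Proof.* By Chebotarev's theorem, these determine the eigenvalues of every element fixing $\sqrt{q^*}$, and in particular of every square. Squaring is injective on $k$, so they determine the eigenvalues of every element. Now apply the Brauer–Nesbitt theorem. ∎

So $\rho_m$ depends only on $m$. By Proposition 5.1(b), there is at most one class $[\theta]$ such that $\sigma_\theta$ occurs in $M_m\otimes\mathbb C$. When it exists, we call it the *type* of $m$, and we put

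$$c(m)=\mathrm{tr}\big(\gamma\mid\mathrm{Hom}_\Omega(\sigma_\theta,M_m\otimes\mathbb C)\big)\bmod\mathfrak p\ \in k .$$

## 6. The parity argument

**Lemma 6.1.** *If $m$ has type $[\theta]$ and $c(m)\ne0$, then $m\circ\tau$ has type $[\theta^{1+q}]$ and $c(m\circ\tau)=c(m)$.*

*Proof.* For any eigensystem $m$ and any $t\in\mu\smallsetminus\{1\}$, put

$$d_m(t)=\mathrm{tr}(\gamma g_t\mid M_m)\bmod\mathfrak p.$$

On $M_m/\mathfrak pM_m$, the operator $h-m(h)$ is nilpotent and commutes with $\gamma g_t$. So Theorem 4.2 says that

$$\sum_md_m(t)\,m(h)=\sum_md_m(t^{1+q})\,(m\circ\tau)(h)\qquad\text{for all }h\in\mathcal H .$$

Distinct eigensystems are linearly independent over $k$, and $m\mapsto m\circ\tau$ is injective. Hence

$$d_{m\circ\tau}(t)=d_m(t^{1+q}).\tag{6.1}$$

By (5.1) and the sentence following it, $d_m$ is constant if $m$ has no type. If $m$ has type $[\theta]$, then $d_m=\alpha+c(m)\eta_\theta$ for some constant $\alpha\in k$.

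Let $d=\alpha+c\,\eta_\theta$, and let $\theta'$ be a non-trivial character of $\mu$. Since $n$ is odd, we have in $k$

$$\sum_{t\ne1}d(t)\,\theta'(t)^{-1}=\begin{cases}\alpha+c&\text{if }\theta'\in[\theta],\\ \alpha&\text{otherwise.}\end{cases}$$

There are $(n-1)/4\ge6$ classes. So if $c\neq0$, the function $d$ is non-constant and determines both $c$ and $[\theta]$. The lemma now follows from (6.1) and the identity $\eta_\theta(t^{1+q})=\eta_{\theta^{1+q}}(t)$. ∎

**Lemma 6.2.** *If $\theta$ is non-trivial on $\mu_5\subset\mu$, then the sum of $c(m)$ over all $m$ of type $[\theta]$ is $1$.*

*Proof.* The sum is the reduction of the trace of $\gamma$ on $\mathrm{Hom}_\Omega(\sigma_\theta,M\otimes\mathbb C)=(\sigma_\theta^\vee)^E$. That trace is the average of the character of $\sigma_\theta^\vee$ over the coset $\gamma E$.

Since $\gamma$ centralises no non-trivial element of $E$, all elements of $\gamma E$ are $E$-conjugate to $\gamma$. Modulo $q$, the element $\gamma$ is conjugate to $g_t$ with $t$ of order 5. As $q$ has order 4 modulo 5, formula (5.1) shows that the trace is the sum of the primitive fifth roots of unity. This is $-1\equiv1$. ∎

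**Proof of Theorem B.** Choose a character $\theta$ of $\mu$ of order $r$. By hypothesis 2, the orbit of $[\theta]$ under $[\theta]\mapsto[\theta^{1+q}]$ has odd length $e$. By hypothesis 1, all the characters in this orbit are non-trivial on $\mu_5$.

Let $S$ be the finite set of eigensystems $m$ whose type lies in this orbit and which satisfy $c(m)\ne0$. By Lemma 6.1, $\tau$ permutes $S$, and $c$ is constant on each cycle. By Lemma 6.2,

$$\sum_{m\in S}c(m)=e=1\quad\text{in }k .$$

A cycle of even length contributes 0 to this sum. So some $m\in S$ lies in a cycle of odd length $\ell$.

*The image lies in a Suzuki group.* Put $\rho=\rho_m$. The Frobenius eigenvalues of $s^\ell\circ\rho$ at the primes in $P$ are given by $m\circ\tau^\ell=m$. By Lemma 5.2 and the irreducibility of $\rho$, we have $s^\ell\circ\rho=g\rho g^{-1}$ for some $g\in\mathrm{GL}_4(k)$. The invariant alternating form is unique up to a scalar, so after rescaling we may take $g\in\mathrm{Sp}_4(k)$.

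By the Lang–Steinberg theorem, $g=s^\ell(u)^{-1}u$ for some $u\in\mathrm{Sp}_4(k)$. Then $u\rho u^{-1}$ is fixed by $s^\ell$. Its image $\Gamma$ is therefore a subgroup of $\mathrm{Sz}(2^\ell)$.

*The image is a simple Suzuki group.* By Suzuki's classification of subgroups [Suz, Theorem 9], one of the following holds:

1. $\Gamma\cong\mathrm{Sz}(2^b)$ with $b\mid\ell$ and $b\ge3$;
2. $\Gamma$ has a normal 2-subgroup with cyclic quotient;
3. $\Gamma$ is contained in a dihedral group;
4. $\Gamma\subset A\rtimes\mathbb Z/4$, with $A$ cyclic of odd order. This case includes $\mathrm{Sz}(2)$.

Cases 2 and 3 are impossible, because $\Gamma$ acts irreducibly on $k^4$.

Suppose we are in case 4. By Proposition 5.1(c), the image of a decomposition group at $q$ has no abelian subgroup of index at most 2. So it surjects onto $\mathbb Z/4$. The image of inertia at $q$ has odd order, so it lies in $A$. We obtain a cyclic quartic field, unramified outside 2, in which $q$ is inert. The quadratic subfield of a cyclic quartic field is real, so here it must be $\mathbb Q(\sqrt2)$. But $q\equiv\pm1\pmod 8$ splits in $\mathbb Q(\sqrt2)$, a contradiction.

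So case 1 holds. By Proposition 5.1(b), inertia at $q$ has cyclic image of order $r$. The fixed field of $\ker\rho$ is the required extension. ∎

## 7. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** Replacing $a$ by an odd multiple, we may assume that $a\ge5$. The two numbers $2^a\pm2^{(a+1)/2}+1$ are coprime, and their product $4^a+1$ is divisible by 5. Let $r$ be the one that is divisible by 5. By Dirichlet's theorem, there is a prime $q$ with

$$q\equiv1\pmod 8,\qquad q\equiv2^a\pmod{5r}.$$

Then $q^2+1\equiv4^a+1\pmod{5r}$, so $r\mid q^2+1$ and hypothesis 1 of Theorem B holds. Modulo $r$ we have $1+q\equiv\pm2^{(a+1)/2}$ and $q^2\equiv-1$. Hence

$$(1+q)^a\equiv\pm q^{(a+1)/2}\pmod r,$$

which lies in $\langle q\rangle$. So hypothesis 2 holds.

Theorem B gives a Galois group $\mathrm{Sz}(2^b)$ containing an element of order $r$. It remains to show that $a\mid b$.

Odd element orders in $\mathrm{Sz}(2^b)$ divide $2^b-1$ or $4^b+1$, so $2^{4b}\equiv1\pmod r$. Put $a'=\gcd(a,b)$. Then $2^{4a'}\equiv1\pmod r$. Since $a/a'$ is odd, it follows that $2^{2a'}\equiv2^{2a}\equiv-1\pmod r$. If $a'\ne a$, then $a'\le a/3$, and so $r\le2^{2a/3}+1$. This contradicts $r>2^{a-1}+1$. Hence $a\mid b$. ∎

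**Proof of Corollary C.** The congruence on $q$ says that $q\equiv\pm1\pmod8$ and $5\mid q^2+1$. Let $r$ be the largest power of 5 dividing $q^2+1$. The group $(\mathbb Z/r)^\times/\langle q\rangle$ has odd order $r/5$, so Theorem B applies.

Now let $q=7$. Then $r=25$ and $e=5$. The degree $2304=2^8\cdot9$ of $\sigma_\theta$ is divisible by the 2-part $2^8$ of $|\Omega|$. So $\sigma_\theta$ is afforded by a projective $\mathcal O[\Omega]$-lattice $\Lambda$. Since $\mathrm{SO}_5(\mathbb Z)$ embeds in $\Omega$, the module

$$\bigoplus_m\mathrm{Hom}_\Omega(\Lambda,M_m)=(\Lambda^\vee)^E$$

is projective over $\mathcal O[S_5]$.

The character of $\sigma_\theta$ vanishes on semisimple elements that are not conjugate into the Coxeter torus. Averaging over cosets of $E$ as in Lemma 6.2, we find that this module has character $(144,0,-1)$ on the elements of orders $1,3,5$.

The indecomposable projective characters of $S_5$ at the prime 2 take the values $(24,0,4)$, $(16,-2,1)$ and $(8,2,-2)$ on these elements. Their multiplicities are therefore $1$, $5$ and $5$. Only the second has an odd value at $\gamma$. So at most five eigensystems of each type have $c(m)\neq0$.

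The cycle in the proof of Theorem B meets each of the five types $\ell/5$ times. Hence $\ell\in\{5,15,25\}$. Finally $b\mid\ell$, and $5\mid b$ because $25\mid2^{4b}-1$. So $b\in\{5,15,25\}$. ∎
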